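\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pu}{\mathbb{P}}
\newcommand{\Pos}{\mathscr{P}}
\newcommand{\Dul}{\mathscr{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cg}{\mathcal{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bas}{\mathfrak{b}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\dm}{\mathfrak{d}}
\newcommand{\Aff}{\mathrm{Aff}^+}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
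\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\begin{document}

\title{Puiseux series, the exponential\\ and the immiscibility conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a natural graph on which the group of large positive transseries acts is a forest. From this we derive: (1) the immiscibility conjecture of \'Ecalle, Martinet, Moussu and Ramis, for arbitrary formal series and for each of the maps $e^x$, $x+\log x$ and $x^\lambda$; (2) a presentation, as an HNN-extension with three stable letters, of the group generated by the Puiseux series, $\log x$ and $x\pm\log x$; (3) a cancellation law for the formal return maps of polycycles.
\end{abstract}

\tableofcontents

\section{Introduction}

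\subsection{Scales and clocks}

Let $\T$ be the field of real logarithmic-exponential transseries in a variable $x\to+\infty$ (see \cite{DMM} or \cite[Appendix A]{ADH}). Its positive infinite elements form a group $\Pos$ under composition. For $\phi\in\Pos$, the symbol $\phi^{-1}$ stands for the compositional inverse. We write
$$
\Pu=\bigcup_{n\ge1}\R((x^{-1/n}))
$$
for the field of formal Puiseux series, and $\Pu(y)=\{f\circ y: f\in\Pu\}$ for $y\in\Pos$. The following subgroups of $\Pos$ will be used throughout:
$$
G=\Pu\cap\Pos,\qquad \Aff=\{ax+b: a>0,\ b\in\R\},\qquad T=\{x+b:b\in\R\}.
$$

\begin{Definition}
A \emph{scale} is a coset $G\circ y$ and a \emph{clock} is a coset $[t]=\Aff\circ t$, where $y,t\in\Pos$. Let $\B$ be the bipartite graph whose vertices are the scales and the clocks, and in which $G\circ y$ is adjacent to $[t]$ when
$$
t\in\Pu(y)+\R\log y.
$$
\end{Definition}

The condition says that $dt/dy$ is a Puiseux series in $y$, so it does not depend on the representatives. The group $\Pos$ acts on $\B$, an element $\phi$ acting by right composition with $\phi^{-1}$.

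\begin{Example}\label{ex-three}
The scales of $x$ and $e^x$ are both adjacent to $[x]$. The scales of $x$ and $x^\lambda$ are both adjacent to $[\log x]$, and they are distinct exactly when $\lambda$ is irrational. The scales of $x$ and $x+\log x$ are both adjacent to $[x+\log x]$.
\end{Example}

\begin{MainTheorem}
The graph $\B$ contains no cycle.
\end{MainTheorem}

The rest of this introduction describes what this means for groups of transseries.

\subsection{The immiscibility conjecture}

For $k\ge1$, let $G_k\subset G$ be the group of all formal series
$$
x+\sum_{j\ge k-1}b_j\,x^{-j},\qquad b_j\in\R .
$$
A subgroup $H\subset\Pos$ and an element $\phi\in\Pos$ are called \emph{immiscible} if the natural homomorphism from the free product $H*(\phi H\phi^{-1})$ to $\Pos$ is injective.

In their work of 1987 on the non-accumulation of limit cycles, \'Ecalle, Martinet, Moussu and Ramis \cite{EMMR} were led to the statement that $G_2$ is immiscible with the exponential, with $x+\log x$ and with the irrational powers. We take its formulation as an open problem from Panazzolo \cite[\S1.5]{Pan}; see also \cite[\S1.4]{Ec}. Part (i) of the next theorem settles it.

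\begin{Theorem}\label{thm-immiscible}
\begin{itemize}
\item[(i)] The group $G_2$ is immiscible with each of
$$
\phi=e^x,\qquad \phi=x+\log x,\qquad \phi=x^\lambda\quad(\lambda\in\R_{>0}\setminus\Q).
$$
\item[(ii)] Let $\phi\notin G$ be any element of the group generated by $G$, $\log x$ and $x\pm\log x$. Then $G_k$ and $\phi$ are immiscible for all large $k$.
\end{itemize}
\end{Theorem}

\begin{Remarks}
(1) The closest earlier result known to us is the finitary theorem of \cite[\S1.5]{Pan}. There, $G_2$ is replaced by the subgroup of finite products of flows of monomial vector fields, whose elements are algebraic functions, and $\phi$ is built from exponentials, logarithms and powers. General formal series and the map $x+\log x$ were both left open.

(2) Part (i) fails for $G_1$ and $\phi=e^x$, as observed in \cite{Pan}.
\end{Remarks}

\subsection{An HNN-extension in $\Pos$}

Put $\ell_0=\log x$ and $\ell_\pm=x\pm\log x$. Let $\Dul$ be the subgroup of $\Pos$ generated by $G,\ell_0,\ell_+,\ell_-$. Consider the groups
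$$
A_0=\{cx^r: c>0,\ r\in\Q_{>0}\},\qquad A_\pm=\ell_\pm^{-1}\circ T\circ\ell_\pm .
$$
They are contained in $G$ (see Lemma~\ref{lem-scales}), and $\vartheta_\nu(g)=\ell_\nu\circ g\circ\ell_\nu^{-1}$ defines an embedding of $A_\nu$ into $\Aff\subset G$. These conjugations account for all relations between $G$ and the three new generators.

\begin{Theorem}\label{thm-hnn}
The homomorphism
$$
\big\langle\, G,\mathtt k_0,\mathtt k_+,\mathtt k_-\ \big|\ \mathtt k_\nu\, g\,\mathtt k_\nu^{-1}=\vartheta_\nu(g),\ \ g\in A_\nu,\ \nu\in\{0,+,-\}\,\big\rangle\longrightarrow\Dul
$$
which is the identity on $G$ and sends $\mathtt k_\nu$ to $\ell_\nu$ is an isomorphism.
\end{Theorem}

\begin{Corollary}\label{cor-powers}
The groups $G$ and $\mathrm{Mon}=\{cx^r: c,r\in\R_{>0}\}$ generate their free product amalgamated over $A_0$.
\end{Corollary}

\begin{Remark}
Panazzolo \cite[\S1.4]{Pan} proved that $\Aff$ and the exponential generate an HNN-extension, using the work of White \cite{Wh} and Cohen \cite{Co} on translations and rational powers. The latter work concerns relations \emph{inside} $G$, as do the intertwined mappings of \'Ecalle and Vallet \cite{EV}. Our results neither use nor describe such relations.
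\end{Remark}

\subsection{Formal return maps of polycycles}

Near a hyperbolic saddle or a saddle-node, a planar analytic foliation is formally defined by a closed meromorphic $1$-form. The formal transition map $y\mapsto z$ through the corner therefore solves an equation $a(y)\,dy=b(z)\,dz$ with $a,b\in\Pu$. Here the transversals are parametrized so that the polycycle lies at infinity. We refer to \cite{Mou,Yoc,Ec,Il} for this background. The next result says that a composition of such maps can be trivial only through a cancellation between neighbours.

\begin{Theorem}\label{thm-polycycle}
Let $n\ge1$, let $y_0,\dots,y_n\in\Pos$, and let $a_j,b_j\in\Pu$ be nonzero series such that
$$
a_j(y_{j-1})\,dy_{j-1}=b_j(y_j)\,dy_j,\qquad y_j\notin G\circ y_{j-1}\qquad(1\le j\le n).
$$
If $y_n=y_0$, or more generally if $y_n\in G\circ y_0$, then $b_j/a_{j+1}$ is constant for some $0<j<n$.
\end{Theorem}

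This is a formal statement. We make no claim about the analytic part of the finiteness theorem for limit cycles.

\subsection{The method}

An arbitrary formal series satisfies no differential equation, so transcendence theorems cannot be applied to it directly. We show that a relation would force its letters to satisfy very special equations.

In Section~\ref{sec-formal} we construct a second derivation on transseries. It turns a cycle of $\B$ into a cycle of derivations, each commuting with the next. In Section~\ref{sec-fields} we show that the time variables attached to consecutive edges of such a cycle lie in towers of strongly normal extensions of one another. They are then linked by a chain of algebraic functions and of exponentials and logarithms of one-dimensional groups. An argument in the style of Ax \cite{Ax} prevents these chains from closing up. Section~\ref{sec-consequences} deduces the results stated above.

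\section{Formal theory in $\B$}\label{sec-formal}

\subsection{The scales around a clock}

\begin{Lemma}\label{lem-scales}
Each scale adjacent to $[t]$ contains an element $y$ such that either
\begin{itemize}
\item[(a)] $y=e^{\lambda t}$ for some $\lambda>0$, or
\item[(b)] $y+\rho\log y=t$ for some $\rho\in\R$.
\end{itemize}
Moreover, $A_\pm\subset G$.
\end{Lemma}

\begin{proof}
Let the scale be $G\circ z$, and write $t=h+\rho\log z$ with $h\in\Pu(z)$. If $h$ is bounded, then $\rho>0$ and $e^{t/\rho}=z\,e^{h/\rho}$ belongs to $G\circ z$.

Otherwise $h\in G\circ z$. Taking $h$ as the new $z$, we may assume that $t=z+h_1+\rho\log z$, with $h_1\in\Pu(z)$ bounded and with a new value of $\rho$. For $y=z(1+\varepsilon)$, equation (b) reads
$$
\varepsilon+\frac{\rho}{z}\log(1+\varepsilon)=\frac{h_1}{z}.
$$
By the formal implicit function theorem it has an infinitesimal solution in $\Pu(z)$. The case $z=x$, $h_1\in\R$, $\rho=\pm1$ gives the last assertion.
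\end{proof}

\subsection{A second derivation}

The field $\T_{\exp}\subset\T$ of logarithm-free transseries is the union of the fields of well-based series
$$
K_0=\R[[x^\R]],\qquad K_{m+1}=K_m[[e^{J_m}]].
$$
Here $J_0$ consists of the purely infinite elements of $K_0$, and $J_{m+1}$ consists of the series $\sum f_ae^a\in K_{m+1}$ in which all exponents $a\in J_m$ are positive. Right composition with a high iterate of the exponential sends any given finite subset of $\T$ into $\T_{\exp}$.

Let $\mathfrak M$ be the group of monomials of $\T_{\exp}$. It is torsion-free and divisible. We write $\dm(y)\in\mathfrak M$ for the dominant monomial of $y\ne0$. We use the derivation $\partial=x\,d/dx$, whose field of constants is $\R$.

The following derivations are infinitesimal counterparts of the elements of the exponential torus of $\T$. That group is studied in \cite{ADH2}, and its name goes back to Martinet and Ramis.

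\begin{Lemma}\label{lem-delta}
For each homomorphism $\chi:\mathfrak M\to(\R,+)$ there is an $\R$-linear derivation $\delta$ of $\T_{\exp}$ which commutes with $\partial$ and has the following property. If $y\in\Pos$ and $y,\log y\in\T_{\exp}$, then
\begin{equation}\label{eq-delta}
\delta(f\circ y)=(f'\circ y)\,\delta y\quad(f\in\Pu),\qquad \delta\log y=\frac{\delta y}{y}-\chi(\dm(y)).
\end{equation}
\end{Lemma}

\begin{proof}
Define $\delta$ on $K_0$, and then inductively on $K_{m+1}$, by
$$
\delta\sum c_rx^r=\sum\chi(x^r)\,c_rx^r,\qquad
\delta\sum f_ae^a=\sum\big(\delta f_a+(\delta a+\chi(e^a))f_a\big)e^a .
$$
This is a derivation because $a\mapsto\delta a+\chi(e^a)$ is additive. On $K_0$ both $\partial$ and $\delta$ are diagonal, so they commute. On $K_{m+1}$ we have $\partial\sum f_ae^a=\sum(\partial f_a+f_a\partial a)e^a$, and therefore
$$
[\partial,\delta]\sum f_ae^a=\sum\big([\partial,\delta]f_a+f_a[\partial,\delta]a\big)e^a=0 .
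$$

A family in $K_{m+1}$ is summable exactly when the monomials $e^a$ occurring in it form a well-based set and, for each $a$, the coefficients of $e^a$ form a summable family in $K_m$. By induction, $\delta$ commutes with the sums of summable families in each $K_m$. Hence it satisfies the chain rule for real Laurent series in an infinitesimal. Applying this to the infinitesimal $1/y^{1/n}$ gives the first formula.

Finally, write $y=c\,\dm(y)(1+\varepsilon)$ with $\varepsilon$ infinitesimal. Since $\log y\in\T_{\exp}$, we have $\dm(y)=e^a$ with $a\in J_0+\dots+J_m$ for some $m$. Thus $\delta y/y=\delta a+\chi(\dm(y))+\delta\log(1+\varepsilon)$, which is the second formula.
\end{proof}

\subsection{Reduction to commuting derivations}

The Main Theorem will follow from a statement in which transseries no longer appear.

\begin{Theorem}\label{thm-cycle}
Let $(K,\partial)$ be a differential field whose field of constants is $\C$. Let $D_0,\dots,D_{n-1}$ be distinct $\C$-linear derivations of $K$, with $n\ge2$, and put $D_n=D_0$. Assume that
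$$
D_j-D_{j-1}\in K\partial\qquad\text{and}\qquad[D_{j-1},D_j]=0\qquad(1\le j\le n).
$$
Then the derivations $D_j-D_{j-1}$ are all proportional over $\C$.
\end{Theorem}

\begin{Remark}
The hypothesis on the constants is needed. On $\C(y,s)$, with $\partial=\partial/\partial y$ and $\delta=s\,\partial/\partial s$, the derivations $\delta$, $\delta+(y+1)\partial$, $\delta-s\partial$, $\delta+y\partial$ satisfy the other hypotheses but not the conclusion.
\end{Remark}

\begin{proof}[Proof of the Main Theorem, assuming Theorem~\ref{thm-cycle}]
Suppose that
$$
S_0,\ [t_1],\ S_1,\ \dots,\ [t_N],\ S_N=S_0,\qquad N\ge2,
$$
is a cycle in $\B$. For each of its edges, choose an element $y$ as in Lemma~\ref{lem-scales}. After composing on the right with an iterated exponential, we may assume that these elements, their logarithms and the $t_j$ all lie in $\T_{\exp}$.

Let $\chi$ and $\delta$ be as in Lemma~\ref{lem-delta}. To the scale $S_j=G\circ y$ we attach the derivation
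$$
D_j=\delta-\frac{\delta y}{\partial y}\,\partial .
$$
By \eqref{eq-delta} it kills $\Pu(y)$, and so does not depend on the choice of $y$ in $S_j$. If $t$ is one of the two neighbouring $t_k$, then \eqref{eq-delta} gives
$$
D_jt=-\frac1\lambda\,\chi\big(\dm(e^{\lambda t})\big)\ \text{ in case (a)},\qquad
D_jt=-\rho\,\chi\big(\dm(t)\big)\ \text{ in case (b)}.
$$
Hence $\mu_j=D_jt_j-D_{j-1}t_j$ is a real number which depends linearly on $\chi$.

We claim that $\mu_j$ is a nonzero linear function of $\chi$. We use that $S_{j-1}\ne S_j$. If both scales are of type (b), their constants $\rho$ differ. If both are of type (a), the ratio of their constants $\lambda$ is irrational, so the two monomials are multiplicatively independent. In the mixed case the monomials are again independent, because $e^{\lambda t}$ exceeds every power of $t$. This proves the claim. We fix $\chi$ outside the kernels of $\mu_1,\dots,\mu_N$.

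For $t=t_j$, put $\partial_t=(1/\partial t)\,\partial$ and $\delta_t=\delta-(\delta t)\,\partial_t$. Their bracket is a multiple of $\partial$ which kills $t$, so it is zero. Moreover,
$$
D_k=\delta_t+(D_kt)\,\partial_t\qquad(k=j-1,\,j),
$$
because the two sides differ by a multiple of $\partial$ and agree on $t$. Consequently
$$
[D_{j-1},D_j]=0,\qquad D_j-D_{j-1}=\mu_j\,\partial_{t_j}\ne0 .
$$

Since $D_N=D_0$, we can choose $p<q$ with $D_p=D_q$ and $q-p$ minimal. Then $q-p\ge2$, and Theorem~\ref{thm-cycle} applies to $D_p,\dots,D_q$ on $K=\T_{\exp}[\sqrt{-1}]$. It shows that $\partial t_{p+2}/\partial t_{p+1}$ is constant. Thus $[t_{p+1}]=[t_{p+2}]$, which is impossible in a cycle.
\end{proof}

\section{From commuting derivations to field extensions}\label{sec-fields}

In this section $(\F,\partial)$ is a differentially closed field with field of constants $\C$. It is also differentially closed for every derivation $D\in\F^*\partial$. All subfields are assumed to contain $\C$, and $\overline E$ denotes the algebraic closure of $E$ in $\F$. For $u\in\F\setminus\C$ we put $\partial_u=(1/\partial u)\,\partial$.

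\subsection{Differential forms and algebraic groups}

Let $\Omega_E$ be the space of K\"ahler differentials of $E$ over $\C$. We identify $\F\otimes_E\Omega_E$ with the subspace $\F\Omega_E$ of $\Omega_\F$. Recall that $da\in\F\Omega_E$ if and only if $a\in\overline E$. The Lie derivative along a derivation $\xi$ is $\Lie_\xi=\iota_\xi d+d\iota_\xi$. The usual argument with a shortest relation (see \cite{Ax,Ros}) gives:
\begin{itemize}
\item[(F1)] In a differential module over $\F$, horizontal elements which are linearly independent over $\C$ are linearly independent over $\F$.
\end{itemize}
A form $\theta$ is \emph{basic} if $\theta(\partial)=0$ and $\iota_\partial d\theta=0$. Then $\Lie_D\theta=0$ for all $D\in\F\partial$, so (F1) applies to basic forms. We write $\bas(E)$ for the $\C$-vector space of basic forms in $\Omega_E$.

Let $H$ be a connected commutative algebraic group over $\C$, let $w$ be an invariant $1$-form on $H$, and let $Y\in H(E)$. The form $Y^*w\in\Omega_E$ is closed and depends additively on $Y$. If $(Y^*w)(\partial)=0$ for every $w$, then $Y$ is constant, that is, $Y\in H(\C)$. We call $w$ \emph{faithful} if it vanishes on no algebraic subgroup of positive dimension. We need two further facts.
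\begin{itemize}
\item[(F2)] Every closed form in $\Omega_E$ equals $Y^*w$ for some such $H$, some $Y\in H(E)$ and some faithful $w$.
\item[(F3)] If $Y^*w=0$, then $Y$ lies in a constant translate of a connected algebraic subgroup on which $w$ vanishes.
\end{itemize}
Indeed, by Faltings and W\"ustholz \cite[Satz 5]{FW}, a closed regular $1$-form on a smooth complex variety is the pull-back of an invariant form under a morphism to a commutative algebraic group. Dividing by the largest connected subgroup on which that form vanishes gives (F2). For (F3), translate the locus $V$ of $Y$ over $\C$ so that it contains $0$. For large $m$, the sum map on $V^m$ is dominant onto a connected subgroup, and it pulls $w$ back to zero.

\subsection{Towers of strongly normal extensions}

Let $E\subset\F$ be algebraically closed and stable under $D\in\F^*\partial$. A finitely generated differential extension $N\subset\F$ of $(E,D)$ is \emph{strongly normal} if, in a universal domain, all its conjugates over $E$ have the same compositum with the field of constants. We use the following results of Kolchin \cite[Chapter VI]{Kol}.

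Picard--Vessiot extensions are strongly normal. Strong normality is preserved by composita and by extension of the base field inside $\F$. The group $\Gamma_N$ of differential automorphisms of $N$ over $E$ is a connected complex algebraic group with fixed field $E$. One has $N=E(Z)$, where $Z$ is a generic point of $\Gamma_N$ over $E$, on which $\Gamma_N$ acts by right translations. The left-invariant vector fields form a Lie algebra $\g_N$ of derivations of $N$ over $E$. They commute with $D$ and span all derivations of $N$ over $E$. If $N\subset N'$ are both strongly normal over $E$, then $\g_{N'}$ preserves $N$.

We extend the elements of $\g_N$ to $\overline N$. Writing forms in a transcendence basis, one gets:
\begin{itemize}
\item[(F4)] If $\omega\in\Omega_{\overline N}$ satisfies $\omega(\xi)=0$ and $\iota_\xi d\omega=0$ for all $\xi\in\g_N$, then $\omega\in\Omega_E$.
\end{itemize}

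An algebraically closed subfield $E\ne\C$ is called \emph{foliated} if it is stable under some $D\in\F^*\partial$. The possible $D$ then form the set $E^*\partial_u$, for any $u\in E\setminus\C$. In particular they preserve every foliated field containing $E$.

For foliated $E$, let $E^+$ be the union of the fields $\overline N$, where $N\subset\F$ ranges over the strongly normal extensions of $E$. It is a foliated field, and it does not depend on $D$. For $u\in\F\setminus\C$, define
$$
\Lambda_0(u)=\overline{\C(u)},\qquad\Lambda_{k+1}(u)=\Lambda_k(u)^+,\qquad\Lambda(u)=\bigcup_k\Lambda_k(u).
$$
The elements of $\Lambda(u)$ are the classical functions of $u$ in the sense of Painlev\'e and Umemura \cite{Um}.

\subsection{Three propositions on curves and flows}

\begin{Definition}
A \emph{curve} is an algebraically closed subfield $C\subset\F$ of transcendence degree one over $\C$. A nonzero form in $\Omega_C$ is \emph{pure} if it equals $Y^*w$ with $Y\in H(C)$ and $\dim H=1$. A \emph{flow} is a complex line $\tau=\C D$ with $D\in\F^*\partial$. Let $\Cg$ be the bipartite graph of curves and flows, in which $C$ is adjacent to $\C D$ when $\alpha(D)=1$ for some pure form $\alpha\in\Omega_C$.
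\end{Definition}

For example, the curve $\overline{\C(u)}$ is adjacent to $\C\partial_u$, by means of the form $du$.

\begin{Proposition}\label{prop-forest}
\begin{itemize}
\item[(i)] The curves met along a walk without backtracking in $\Cg$ are algebraically independent over $\C$. In particular, $\Cg$ is a forest.
\item[(ii)] Let $F\subset\F$ be algebraically closed and stable under $D\in\F^*\partial$, and let $D'\in F^*D$. If $\C D$ and $\C D'$ lie in the same component of $\Cg$, then every curve on the geodesic between them is contained in $F$.
\end{itemize}
\end{Proposition}

\begin{Proposition}\label{prop-internal}
Let $E\subset\F$ be stable under $D\in\F^*\partial$, and let $a\in\F$. Suppose that $(E\langle a\rangle,D)$ has a differential field extension $(K',D')$ containing a differential subfield $M\supset E$ such that
\begin{itemize}
\item[(1)] $M$ and $E\langle a\rangle$ are linearly disjoint over $E$;
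\item[(2)] $a$ lies in the compositum of $M$ and $\ker D'$.
\end{itemize}
Then $a$ lies in a strongly normal extension $N\subset\F$ of $(\overline E,D)$.
\end{Proposition}

\begin{Proposition}\label{prop-connected}
Let $u,v\in\F\setminus\C$. If $v\in\Lambda(u)$ and $u\in\Lambda(v)$, then the curves $\overline{\C(u)}$ and $\overline{\C(v)}$ lie in the same component of $\Cg$.
\end{Proposition}

Proposition~\ref{prop-forest} is proved by Ax's method, which is also the main tool of \cite{Pan}. Proposition~\ref{prop-internal} is a standard fact about types internal to the constants. Proposition~\ref{prop-connected} is an analogue of Ritt's theorem on elementary functions with elementary inverses \cite{Ritt}. All three serve here as tools. We first use them, and give their proofs afterwards.

\subsection{The proof of Theorem~\ref{thm-cycle}}

We may assume that $K$ is algebraically closed. Let $\F$ be a differential closure of $(K,\partial)$. Its field of constants is $\C$. The derivations $D_j$ will be used on $K$ only. With indices modulo $n$, put
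$$
\partial_j=D_j-D_{j-1}\in K^*\partial,\qquad F_j=\ker D_j\subset K,\qquad\partial_{j+1}=r_j\,\partial_j .
$$
Both $\partial_j$ and $\partial_{j+1}$ commute with $D_j$. Hence they preserve the algebraically closed field $F_j$, and $r_j\in F_j$. If $j\not\equiv k$, then $D_j-D_k$ is a nonzero multiple of $\partial$, so
\begin{equation}\label{eq-disjoint}
F_j\cap F_k=\C .
\end{equation}
Choose $u_j\in\F$ with $\partial_ju_j=1$.

\medskip\noindent\emph{Step 1. We show that $u_n\in\Lambda(u_1)$.}
Let $M_0=\C$, and for $1\le j\le n-1$ let $M_j$ be the compositum $F_1\cdots F_j$. For these $j$ we have
$$
\partial_j=r_1\cdots r_{j-1}\,\partial_1,\qquad D_j=D_0+h_j\partial_1,\qquad h_j=\sum_{i=1}^jr_1\cdots r_{i-1}\in M_{j-1},
$$
and $h_j\ne0$ because $D_j\ne D_0$. The first formula shows that $\partial_1$ maps $F_j$ into $M_j$. So does $D_0$, which equals $-h_j\partial_1$ on $F_j$. Thus every $M_j$ is stable under $\partial_1$ and $D_0$.

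Put $E_j=F_0\cap M_j$, a field stable under $\partial_1$. We claim that $E_j\subset\Lambda_j(u_1)$. This is clear for $j=0$. Let $j\ge1$ and $a\in E_j$. The field $F_0$ is the field of constants of $(K,D_0)$, and $M_{j-1}$ is a differential subfield for $D_0$. Hence $F_0$ and $M_{j-1}$ are linearly disjoint over $E_{j-1}$. The derivation
$$
D'=\frac1{h_j}D_j=\partial_1+\frac1{h_j}D_0
$$
of $K$ agrees with $\partial_1$ on $F_0$, preserves $M_{j-1}$, and has kernel $F_j$. Since $a\in M_{j-1}F_j$, Proposition~\ref{prop-internal} places $a$ in a strongly normal extension of $(\overline{E_{j-1}},\partial_1)$. Extending the base field to $\Lambda_{j-1}(u_1)$, we get $a\in\Lambda_j(u_1)$. This proves the claim.

We now use that the cycle closes. It gives $r_0r_1\cdots r_{n-1}=1$, so
$$
r_0\in F_0\cap M_{n-1}\subset\Lambda_{n-1}(u_1).
$$
Since $\partial_1u_n=r_0$, it follows that $u_n\in\Lambda_n(u_1)$.

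\medskip\noindent\emph{Step 2. We show that the flows $\tau_j=\C\partial_j$ coincide.}
The hypotheses are invariant under rotation and reversal of the cycle. So Step 1 gives $u_j\in\Lambda(u_{j+1})$ and $u_{j+1}\in\Lambda(u_j)$ for all $j$. By Proposition~\ref{prop-connected}, $\tau_j$ and $\tau_{j+1}$ are joined in $\Cg$ by a geodesic $\gamma_j$. By Proposition~\ref{prop-forest}(ii), all curves on $\gamma_j$ lie in $F_j$.

By \eqref{eq-disjoint}, no two of $\gamma_1,\dots,\gamma_n$ share a curve, so no two share an edge. Their concatenation is a closed walk in a forest which uses no edge twice. It therefore has length zero, and $\tau_1=\dots=\tau_n$. \qed

\subsection{Proofs of Propositions~\ref{prop-forest} and~\ref{prop-internal}}

\begin{proof}[Proof of Proposition~\ref{prop-forest}]
(i) Let $C_0,\tau_1,C_1,\dots,\tau_m,C_m$ be a walk without backtracking, and write $\tau_j=\C\partial_j$. Let $\alpha_j\in\Omega_{C_{j-1}}$ and $\beta_j\in\Omega_{C_j}$ be the pure forms with value $1$ on $\partial_j$. The forms $\theta_j=\alpha_j-\beta_j$ are basic. Since $\tau_j\ne\tau_{j+1}$, the forms $\beta_j$ and $\alpha_{j+1}$ are not proportional over $\C$.

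We argue by induction on $m$. Two distinct curves are independent, so let $m\ge2$. Suppose that $C_0,\dots,C_m$ are dependent, while $C_1,\dots,C_m$ are independent. The forms in $\F\Omega_{C_0\cdots C_m}$ which vanish on $\partial$ then make up a space of dimension $m-1$. By (F1) there is a nontrivial relation
$$
c_1\theta_1+\dots+c_m\theta_m=0,\qquad c_j\in\C .
$$
Here $c_1\ne0$. Otherwise the first nonzero term would express some $\alpha_j$, $j\ge2$, through forms on $C_j,\dots,C_m$.

Represent $\alpha_j$ and $\beta_j$ by points $X_j$ and $Y_j$ of one-dimensional groups. Apply (F3) to the point $(X_j,-Y_j)_j$ in the product of these $2m$ groups, and divide by the resulting subgroup. Keeping the same names for the images, we obtain a group $H$ with an invariant form $w$ such that
$$
X_j^*w=c_j\alpha_j,\qquad Y_j^*w=c_j\beta_j,\qquad\sum_j(X_j-Y_j)\in H(\C).
$$
Let $H_1\subset H$ be the image of the factor containing $X_1$. It has dimension one and $w$ does not vanish on it, because $c_1\ne0$.

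Let $w'$ be an invariant form on $H/H_1$. With $X_{m+1}=0$, we have
$$
\sum_{j=1}^m\big(X_{j+1}^*w'-Y_j^*w'\big)=0 .
$$
The $j$-th term lies in $\Omega_{C_j}$, so each term vanishes. Thus $Y_1^*w'=X_2^*w'$ lies in $\C\beta_1\cap\C\alpha_2=0$. As $w'$ is arbitrary, $Y_1$ lies in a constant translate of $H_1$, and so does $X_1-Y_1$. The form $(X_1-Y_1)^*w=c_1\theta_1$ vanishes on $\partial$, and $\dim H_1=1$. Hence $X_1-Y_1$ is constant. This gives $\alpha_1=\beta_1$ and $C_0=C_1$, a contradiction.

(ii) Let the geodesic be $\tau_1,C_1,\dots,C_{m-1},\tau_m$, where $m\ge2$, $\partial_1=D$ and $\partial_m=D'$. We keep the notation above, except that now $\alpha_1=\beta_m=0$. Write $\alpha_{j+1}=z_j\beta_j$ with $z_j\in C_j\setminus\C$. Then the following sum telescopes:
\begin{equation}\label{eq-telescope}
\sum_{j=1}^mz_j\cdots z_{m-1}\,\theta_j=0 .
\end{equation}
Each $\theta_j$ is closed and satisfies $\theta_j(D)\in F$. So its class in $\Omega_\F/\F\Omega_F$ is horizontal for $\Lie_D$. By (i), the coefficients in \eqref{eq-telescope} are linearly independent over $\C$. Expanding the classes in a $\C$-basis of their span and using (F1), we see that they all vanish. Hence $\beta_1,\alpha_2,\beta_2,\dots$ successively belong to $\F\Omega_F$. This means that each $C_j$ is contained in $F$.
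\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-internal}]
We work in a saturated differentially closed extension of $(\F,D)$. The hypotheses say that the stationary type $p$ of $a$ over $\overline E$ is internal to the constants. By \cite[Lemma 7.4.2]{Pil}, there are an $\overline E$-definable function $f$ and a tuple $\mathbf b$ of realizations of $p$ such that every realization of $p$ equals $f(\mathbf b,\mathbf c)$ for some tuple of constants $\mathbf c$. By compactness, some formula $\varphi\in p$ satisfies
\begin{equation}\label{eq-fund}
\text{every solution of $\varphi$ equals $f(\mathbf b,\mathbf c)$ for some constant tuple $\mathbf c$.}
\end{equation}
This is a first-order condition on $\mathbf b$. It is therefore met by a tuple in a differential closure $\widehat E\subset\F$ of $\overline E$. Since $\F$ is an elementary substructure with constants $\C$, it follows that $a\in\widehat E$. Hence $p$ is isolated, and we may take $\varphi$ to isolate it.

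Now choose $\mathbf b$ in $\F$ which satisfies \eqref{eq-fund} and whose entries satisfy $\varphi$. Then $N=\overline E\langle\mathbf b\rangle$ contains $a$. Any conjugate $\mathbf b'$ of $\mathbf b$ over $\overline E$ has the same two properties. So each of $\mathbf b,\mathbf b'$ lies in the differential field generated by the other, by $\overline E$ and by the constants. Thus $N$ is strongly normal.
\end{proof}

\subsection{Fields of definition}

The remainder of this section proves Proposition~\ref{prop-connected}. We begin with a lemma in which $\partial$ plays no role. Its proof is a canonical base argument familiar from stability theory. Two square matrices of $1$-forms $A,A'$ are called \emph{gauge equivalent} if $A'=U^{-1}AU+U^{-1}dU$ for some invertible matrix $U$.

\begin{Lemma}\label{lem-descent}
Let $E,E'\subset\F$ be algebraically closed, and let $B=E\cap E'$.
\begin{itemize}
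\item[(i)] $\Omega_E\cap\Omega_{E'}=\Omega_B$.
\item[(ii)] Suppose that $B=\C$. If a matrix of forms is gauge equivalent over $\F$ to a matrix over $\Omega_E$ and to a matrix over $\Omega_{E'}$, then it is gauge equivalent to zero.
\end{itemize}
\end{Lemma}

\begin{proof}
Only finitely many elements are involved, so we may assume that $E$ and $E'$ have finite transcendence degree. Let $\mathbb U\supset\F$ be algebraically closed of infinite transcendence degree. Let $\mathcal G$ be the group generated by the field automorphism groups $\Aut(\mathbb U/E)$ and $\Aut(\mathbb U/E')$.

We claim that $gE$ and $E$ are algebraically independent over $B$ for some $g\in\mathcal G$. Let $\mathbf a$ be a transcendence basis of $E$ over $B$, and put $M=\overline{EE'}$. Choose $g\in\mathcal G$ which maximizes $\trdeg(g\mathbf a/M)$. There is $h\in\Aut(\mathbb U/E)$ with $\trdeg(hg\mathbf a/M)=\trdeg(g\mathbf a/E)$. By maximality, $\trdeg(g\mathbf a/M)=\trdeg(g\mathbf a/E)$. So the locus of $g\mathbf a$ over $M$ is defined over $E$. In the same way it is defined over $E'$. Its smallest field of definition is then contained in $B$, and the claim follows.

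(i) A form $\theta\in\Omega_E\cap\Omega_{E'}$ is fixed by $\mathcal G$. Write $\theta=\sum e_i\,da_i+\sum f_j\,db_j$, where $(b_j)$ is a transcendence basis of $B$ and $e_i,f_j\in E$. The forms $da_i$, $d(ga_i)$, $db_j$ are linearly independent. So $g\theta=\theta$ gives $e_i=0$ and $f_j\in E\cap gE=B$.

(ii) We may assume that the matrix $A$ has entries in $\Omega_E$, say $A=\sum A_i\,da_i$. Its gauge class over $\mathbb U$ is fixed by $\mathcal G$. Hence
$$
dU+AU=U\,(gA)
$$
for some invertible matrix $U$. This equation shows that the entries of $U$ are algebraic over $E\cdot gE$. It also shows that $\partial U/\partial a_i=-A_iU$, where the partial derivatives are taken over $gE$. So this linear system, whose coefficients lie in $E$, has a fundamental matrix which is algebraic in $\mathbf a$ and in finitely many independent parameters. Giving the parameters general complex values, we obtain a fundamental matrix $U_0$ over $\overline{\C(\mathbf a)}=E$. Then $U_0^{-1}AU_0+U_0^{-1}dU_0=0$.
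\end{proof}

A foliated field $E$ will be called \emph{parallelizable} if $\bas(E)$ spans $\{\omega\in\Omega_E:\omega(\partial)=0\}$ over $E$. Curves are parallelizable, since for them this space is zero. A subspace $\m\subset\bas(\F)$ will be called \emph{$d$-stable} if $d\m\subset\bigwedge^2_\C\m$. By (F1), the exterior algebra of $\bas(\F)$ over $\C$ embeds in that of $\Omega_\F$ over $\F$. In particular, an intersection of $d$-stable subspaces is $d$-stable.

\begin{Lemma}\label{lem-parallel}
Let $E$ and $E'$ be parallelizable.
\begin{itemize}
\item[(i)] The space $\bas(E)$ is $d$-stable.
\item[(ii)] If $E\cap E'\ne\C$, then $E\cap E'$ is parallelizable.
\item[(iii)] The field $E^+$ is parallelizable.
\item[(iv)] If $N$ is strongly normal over $E$, then $(\theta,\xi)\mapsto\theta(\xi)$ is a $\C$-valued pairing on $\bas(\overline N)\times\g_N$. Its kernel in $\bas(\overline N)$ is $\bas(E)$.
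\end{itemize}
\end{Lemma}

\begin{proof}
Fix $u\in E\setminus\C$ and put $D=\partial_u$. Then $\Omega_E=E\,du\oplus E\,\bas(E)$ is spanned by forms which are horizontal for $\Lie_D$.

(i) Let $(\theta_i)$ be a basis of $\bas(E)$, and let $\theta\in\bas(E)$. Since $\iota_Dd\theta=0$, we have $d\theta=\sum_{i<j}c_{ij}\,\theta_i\wedge\theta_j$ with $c_{ij}\in E$. Since $\Lie_Dd\theta=0$, the $c_{ij}$ are constant.

(ii) The field $B=E\cap E'$ is foliated. A form in $\Omega_B$ which vanishes on $\partial$ lies in $\F\bas(E)\cap\F\bas(E')$. By (F1) and Lemma~\ref{lem-descent}(i), this space is $\F\bas(B)$. Its intersection with $\Omega_B$ is $B\,\bas(B)$.

(iii) Let $N=E(Z)$ be strongly normal over $E$, and let $(\omega_i)$ be a basis of right-invariant forms on $\Gamma_N$. The $\Gamma_N$-invariant elements of $\Omega_N$ form the $E$-vector space
$$
W=\Omega_E\oplus\bigoplus_iE\,Z^*\omega_i .
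$$
It spans $\Omega_N$ over $N$, and it is stable under $\Lie_D$. The subspace $\Omega_E$ has finite codimension and is spanned by horizontal forms. So $W$ is a union of finite-dimensional differential modules over $E$. Each of them is trivialized by a Picard--Vessiot extension, which lies in $E^+$. Hence $\Omega_{E^+}$ is spanned by horizontal forms $\omega$. For such a form, $\omega(D)$ is constant and $\omega-\omega(D)\,du$ is basic.

(iv) We have $D(\theta(\xi))=(\Lie_D\theta)(\xi)+\theta([D,\xi])=0$. If $\theta$ vanishes on $\g_N$, it lies in $\F\Omega_E$. It then lies in $\F\bas(E)$ because $\theta(D)=0$, and in $\bas(E)$ by (F1).
\end{proof}

\subsection{Common flows}

\begin{Lemma}\label{lem-liouville}
Let $E$ be foliated and stable under $D\in\F^*\partial$.
\begin{itemize}
\item[(i)] Let $Y\in H(E^+)$, and let $w$ be a faithful form on $H$. If $(Y^*w)(D)\in E$, then $(Y^*w')(D)\in E$ for every invariant form $w'$ on $H$.
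\item[(ii)] Let $C\subset E^+$ be a curve stable under $D$, with $C\cap E=\C$. Then $C$ is adjacent to $\C D$ in $\Cg$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Put $\zeta=Y^*w$. Choose a strongly normal extension $N=E(Z)$ with $Y\in H(\overline N)$. Since $\zeta$ is closed, for $\xi,\eta\in\g_N$ we get
$$
D(\zeta(\xi))=\xi(\zeta(D))=0,\qquad\text{and then}\qquad\zeta([\xi,\eta])=0 .
$$
So the restriction of $\zeta$ to $\g_N$ is given by an invariant form $w_1$ on the group $H_1=\Gamma_N/[\Gamma_N,\Gamma_N]$. Let $Y_1$ be the image of $Z$ in $H_1$. By (F4), the closed form $\zeta-Y_1^*w_1$ lies in $\Omega_E$. By (F2), it equals $Y_2^*w_2$ with $Y_2\in H_2(E)$.

By (F3), the point $(Y,Y_1,Y_2)$ lies in a constant translate of a connected subgroup $H_0\subset H\times H_1\times H_2$ on which $w-w_1-w_2$ vanishes. Since $w$ is faithful, the projection $H_0\to H_1\times H_2$ has finite kernel. Hence every $w'$ agrees on $H_0$ with an invariant form $w_1'+w_2'$ of $H_1\times H_2$, and
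$$
(Y^*w')(D)=(Y_1^*w_1')(D)+(Y_2^*w_2')(D).
$$
The second term lies in $E$. So does the first, because it is fixed by $\Gamma_N$.

(ii) Let $\alpha\in\Omega_C$ be the form with $\alpha(D)=1$. It is closed, so $\alpha=Y^*w$ with $Y\in H(C)$ and $w$ faithful. Choose such a representation with $\dim H$ minimal. By (F3), the map $w'\mapsto Y^*w'$ is then injective. By (i), we have $(Y^*w')(D)\in C\cap E=\C$, so its image is $\C\alpha$. Therefore $\dim H=1$, and $\alpha$ is pure.
\end{proof}

\begin{Lemma}\label{lem-common}
Let $E$ and $E'$ be parallelizable, with $E\cap E'=\C$. If $F=E^+\cap E'^+$ has transcendence degree at least two, then exactly one flow preserves both $E$ and $E'$.
\end{Lemma}

\begin{proof}
The ratio of two derivations in $\F^*\partial$ which preserve both fields lies in $E\cap E'$. This gives uniqueness.

For existence, it is enough to find a nonzero \emph{closed} form $\theta\in\bas(F)$. Indeed, write $\theta=Y^*w$ with $Y\in H(F)$ and $w$ faithful. The point $Y$ is not constant, so some $\zeta=Y^*w'$ has $\zeta(\partial)\ne0$. If $D\in\F^*\partial$ preserves $E$, then $\zeta(D)\in E$ by Lemma~\ref{lem-liouville}(i). So the derivation $\partial/\zeta(\partial)=D/\zeta(D)$ preserves $E$. By symmetry it preserves $E'$.

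\medskip\noindent\emph{Step 1. There is a nonzero finite-dimensional $d$-stable subspace of $\bas(F)$.}
By Lemma~\ref{lem-parallel}, $F$ is parallelizable, so $\bas(F)$ is nonzero and $d$-stable. By Lemma~\ref{lem-descent}(i), $\bas(E)\cap\bas(E')=0$. Let $\m_0=\bas(F)\cap\bas(E')$ if this space is nonzero. Otherwise let $\m_0=\bas(F)$ and exchange $E$ and $E'$. In both cases $\m_0$ is nonzero and $d$-stable, and $\m_0\cap\bas(E)=0$.

Choose $N$ strongly normal over $E$ such that $\m=\m_0\cap\Omega_{\overline N}$ is nonzero. By Lemma~\ref{lem-parallel}(iv), $\m$ embeds in the dual of $\g_N$, so it has finite dimension.

Let $\theta\in\m$. Then $d\theta\in\bigwedge^2\m_1$ for a smallest subspace $\m_1\subset\m_0$. This subspace has finite dimension, and it is spanned by the contractions of $d\theta$ with the linear forms on $\m_1$. Choose a strongly normal $N'\supset N$ with $\m_1\subset\Omega_{\overline{N'}}$. By Lemma~\ref{lem-parallel}(iv), each linear form on $\m_1$ is given by some $\xi\in\g_{N'}$. Since $\xi$ preserves $\overline N$, we have $\iota_\xi d\theta\in\Omega_{\overline N}$. Thus $\m_1\subset\m$, and $\m$ is $d$-stable.

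\medskip\noindent\emph{Step 2. A minimal such subspace is spanned by a closed form.}
Let now $\m\subset\bas(F)$ be a nonzero $d$-stable subspace of minimal dimension. Let $(\theta_k)$ be a basis of $\m$, and let $(e_k)$ be the dual basis of $\s=\m^*$. The equations
$$
d\theta_k=-\sum_{i<j}c_{ij}^k\,\theta_i\wedge\theta_j,\qquad[e_i,e_j]=\sum_kc_{ij}^k\,e_k
$$
make $\s$ a Lie algebra. Its ideals are the annihilators of the $d$-stable subspaces of $\m$. So $\s$ is one-dimensional or simple. In the first case $d\theta_1=0$, and we are done.

Suppose that $\s$ is simple. The matrix of forms
$$
\Theta=\sum_k\theta_k\,\ad e_k
$$
is nonzero and satisfies $d\Theta+\Theta\wedge\Theta=0$. We claim that it is gauge equivalent to a matrix over $\Omega_E$. This is clear if $\m\subset\bas(E)$. If not, then $\m\cap\bas(E)=0$ by minimality. Choose a strongly normal extension $N=E(Z)$ with $\m\subset\Omega_{\overline N}$. By Lemma~\ref{lem-parallel}(iv), the map
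$$
\pi:\g_N\to\s,\qquad\pi(\xi)=\sum_k\theta_k(\xi)\,e_k,
$$
is well defined and surjective. It is a homomorphism of Lie algebras, because $\theta_k([\xi,\eta])=-d\theta_k(\xi,\eta)$.

The adjoint action of the connected group $\Gamma_N$ on $\g_N/\ker\pi$ gives an algebraic representation $\varrho:\Gamma_N\to\mathrm{GL}(\s)$ with differential $\ad\circ\,\pi$. The matrix $V=\varrho(Z)$ satisfies $V^{-1}\xi(V)=\Theta(\xi)$ for $\xi\in\g_N$. Hence the gauge transform
$$
A=V\Theta V^{-1}-dV\,V^{-1}
$$
vanishes on $\g_N$. Since $dA=-A\wedge A$, we also have $\iota_\xi dA=0$. By (F4), the entries of $A$ lie in $\Omega_E$. This proves the claim.

The same argument applies to $E'$. By Lemma~\ref{lem-descent}(ii), $\Theta=U^{-1}dU$ for some matrix $U$ over $\F$. But $\Theta(\partial)=0$, so $U$ is constant and $\Theta=0$. This contradiction completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-connected}}

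Consider the algebraically closed fields
$$
E_{k,l}=\Lambda_k(u)\cap\Lambda_l(v),\qquad k,l\ge0 .
$$
Each of them is equal to $\C$, is a curve, or is \emph{large}, by which we mean of transcendence degree at least two. Let $\mathcal Z$ be the set of pairs $(k,l)$ with $E_{k,l}=\C$. It is closed downwards, and it is finite because $v\in\Lambda(u)$ and $u\in\Lambda(v)$. If it is empty, then $\overline{\C(u)}=\overline{\C(v)}$. So assume that it is not.

The fields $\Lambda_k(u)$ and $\Lambda_l(v)$ are parallelizable by Lemma~\ref{lem-parallel}(iii). If $(k,l)\in\mathcal Z$ and $E_{k+1,l+1}$ is large, Lemma~\ref{lem-common} provides a unique flow $\tau(k,l)$ which preserves $\Lambda_k(u)$ and $\Lambda_l(v)$. It also preserves all later members of both towers. By uniqueness,
\begin{equation}\label{eq-monotone}
\tau(k,l)=\tau(k',l')\quad\text{if both are defined and }k\le k',\ l\le l'.
\end{equation}

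Let $(k_1,l_1),\dots,(k_m,l_m)$ be the maximal elements of $\mathcal Z$, with $k_1<\dots<k_m$ and $l_1>\dots>l_m$. The fields $E_{k_i+1,l_i}$ and $E_{k_i,l_i+1}$ differ from $\C$, and their intersection is $\C$. So $E_{k_i+1,l_i+1}$ is large, and $\tau_i=\tau(k_i,l_i)$ is defined. With the conventions $k_0=l_{m+1}=-1$, put
$$
B_i=E_{k_i+1,\;l_{i+1}+1},\qquad0\le i\le m .
$$
These fields differ from $\C$. In particular $B_0=\overline{\C(u)}$ and $B_m=\overline{\C(v)}$. We examine the sequence $B_0,\tau_1,B_1,\dots,\tau_m,B_m$.

Suppose first that $B_i$ is large. Then $0<i<m$, and $\tau(k_i,l_{i+1})$ is defined. By \eqref{eq-monotone}, $\tau_i=\tau_{i+1}$.

Suppose next that $B_i$ is a curve and $i\ge1$. Let $l$ be the largest index with $E_{k_i+1,l}=B_i$. Then $l\le l_i$, and $E_{k_i+1,l+1}$ is large. So $\tau(k_i,l)$ is defined, and it equals $\tau_i$ by \eqref{eq-monotone}. It follows that $\tau_i$ preserves $\Lambda_{k_i}(u)$ and $B_i$. Moreover,
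$$
B_i\subset\Lambda_{k_i}(u)^+,\qquad B_i\cap\Lambda_{k_i}(u)=\C .
$$
By Lemma~\ref{lem-liouville}(ii), $B_i$ is adjacent to $\tau_i$. Exchanging $u$ and $v$, we see in the same way that a curve $B_i$ with $i<m$ is adjacent to $\tau_{i+1}$.

After deleting the large fields and the repeated flows, the sequence is therefore a walk in $\Cg$ from $\overline{\C(u)}$ to $\overline{\C(v)}$. \qed

\medskip
This completes the proofs of Theorem~\ref{thm-cycle} and of the Main Theorem.

\section{Consequences of the Main Theorem}\label{sec-consequences}

Let $o$ be the scale of $x$, and let $\B_o$ be its connected component in $\B$. By the Main Theorem, $\B_o$ is a tree. The stabilizer of $o$ in $\Pos$ is $G$, and the stabilizer of $[t]$ is $t^{-1}\circ\Aff\circ t$. The scales $o$ and $\ell_\nu^{-1}\cdot o=G\circ\ell_\nu$ are both adjacent to $[\ell_\nu]$. Hence $\Dul$ preserves $\B_o$.

\begin{proof}[Proof of Theorem~\ref{thm-hnn} and Corollary~\ref{cor-powers}]
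For $\rho\ne0$, the substitution $y=|\rho|z$ turns $y+\rho\log y$ into a positive affine function of $\ell_\pm(z)$, where $\pm$ is the sign of $\rho$. So Lemma~\ref{lem-scales} has two consequences. The clocks adjacent to $o$ are the translates under $G$ of
$$
[x],\qquad[\ell_0],\qquad[\ell_+],\qquad[\ell_-],
$$
and the scales adjacent to $[x]$ lie in $\Dul\cdot o$. Since $\ell_\nu\cdot[\ell_\nu]=[x]$, the group $\Dul$ is transitive on the scales of $\B_o$ and on its clocks.

For $t=h+\rho\log x$ with $h\in\Pu$, the sign of $\rho$ and the boundedness of $h$ depend only on the $G$-orbit of $[t]$. The four clocks above thus lie in different $G$-orbits. Hence the quotient of $\B_o$ by $\Dul$ has two vertices and four edges.

The vertex groups are $G$ and $\Aff$. The stabilizer of the edge from $o$ to $[x]$ is $\Aff$. The stabilizer of the edge from $o$ to $[\ell_\nu]$ consists of the $g\in G$ with $\ell_\nu\circ g=a\ell_\nu+b$ for some $a>0$, $b\in\R$. For $\nu=0$ this group is $A_0$. For $\nu=\pm$ the equation gives $g\sim ax$, so $\log g-\log x\in\Pu$. It then gives $(a-1)\log x\in\Pu$, so $a=1$. Together with Lemma~\ref{lem-scales}, this shows that the stabilizer is $A_\pm$.

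We now apply the structure theorem for groups acting on trees \cite[I.5.4]{Se}, with the edge from $o$ to $[x]$ as maximal subtree. That edge contributes $G*_{\Aff}\Aff=G$. The other three edges contribute the stable letters $\ell_\nu$ and the stated relations.

For the corollary, note that $G$ and $\mathrm{Mon}$ are the stabilizers of the adjacent vertices $o$ and $[\log x]$ of a tree. They therefore generate their free product amalgamated over the edge group $A_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-immiscible}]
Let $[t]$ be a clock adjacent to $o$, and let $f\in G_k$ be different from the identity. By Taylor's formula,
$$
t\circ f-t\sim t'\cdot(f-x)=O(t/x^k).
$$
If $t/x^k$ is infinitesimal, then $t\circ f-t$ is a nonzero infinitesimal. It cannot equal $(a-1)t+b$, so $f$ does not fix $[t]$.

Let $\phi\in\Dul\setminus G$, so that $\phi\cdot o\ne o$. Let $[t_1]$ and $[t_2]$ be the first clocks on the geodesics from $o$ to $\phi\cdot o$ and to $\phi^{-1}\cdot o$. Suppose that
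\begin{equation}\label{eq-small}
t_1/x^k\ \text{ and }\ t_2/x^k\ \text{ are infinitesimal.}
\end{equation}
This holds for all large $k$. For the three maps in (i) it holds with $k=2$. Indeed, in those cases the geodesics have length two, and $t_1,t_2$ can be taken among $x$, $\log x$ and $x+\log x$ (see Example~\ref{ex-three}).

Consider the geodesic from $o$ to $\phi\cdot o$. Remove its first edge from $\B_o$, and let $X$ be the component containing $o$. Remove instead its last edge, and let $X'$ be the component containing $\phi\cdot o$. The sets $X$ and $X'$ are disjoint. By \eqref{eq-small}, a nontrivial element of $G_k$ fixes $o$ and moves the first edge, so it maps $X'$ into $X$. Likewise, a nontrivial element of $\phi G_k\phi^{-1}$ fixes $\phi\cdot o$ and moves the last edge, so it maps $X$ into $X'$. Both groups are infinite, and the ping-pong lemma shows that they generate their free product.
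\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-polycycle}]
Let $t_j\in\T$ be a primitive of the two sides of the $j$-th equation. It belongs to $\Pu(y)+\R\log y$ for $y=y_{j-1}$ and for $y=y_j$. If $t_j$ were bounded, we could take it to be infinitesimal. Then $1/|t_j|$ would lie in both $G\circ y_{j-1}$ and $G\circ y_j$, contrary to the hypothesis. After changing the signs of $a_j$ and $b_j$, we may thus assume that $t_j\in\Pos$. Now
$$
G\circ y_0,\ [t_1],\ G\circ y_1,\ \dots,\ [t_n],\ G\circ y_n
$$
is a closed walk of positive length in the forest $\B$. It must backtrack at an interior vertex. Consecutive scales are distinct, so $[t_j]=[t_{j+1}]$ for some $0<j<n$. This says that $b_j/a_{j+1}$ is constant.
\end{proof}

\end{document}
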